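\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\calO}{\mathcal{O}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Valuations with finitely generated value group]{On the local uniformization of valuations with finitely generated value group}
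\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local uniformization, in every dimension and every positive characteristic and without extending the function field, for real valuations of transcendence defect at most two whose value group is finitely generated and whose residue field is the perfect ground field. It follows that, on a fourfold over an algebraically closed field, every valuation with finitely generated value group can be uniformized. The proof attaches a unipotent group scheme to an immediate extension of valued fields and shows, by means of Cartier operators, that this group scheme is split.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
This paper concerns Zariski's local uniformization problem in characteristic $p>0$. Let $K$ be a finitely generated field of transcendence degree $n$ over a perfect field $k$, and let $\nu$ be a valuation of $K$ which is trivial on $k$. One says that $\nu$ \emph{admits local uniformization} if every finite subset of the valuation ring $\calO_\nu$ lies in a regular local ring which is essentially of finite type over $k$, has fraction field $K$, and is dominated by $\calO_\nu$. This is resolution of singularities along $\nu$. Zariski \cite{Za} proved it in characteristic zero. In characteristic $p$ it is open for $n\geq 4$.

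The usual measure of the complexity of $\nu$ is its \emph{transcendence defect}: this is $n$, minus the rational rank of the value group, minus the transcendence degree of the residue field. Valuations of transcendence defect zero are called Abhyankar valuations. We consider valuations for which $K$ is an immediate extension of a subfield carrying a monomial valuation, and we uniformize them when the transcendence defect is at most two. There is no condition on $n$ or on $p$.

\subsection{}
The following cases are in the literature. A) Surfaces were treated by Abhyankar \cite{Ab}, and threefolds in all characteristics by Cossart and Piltant; see \cite{CP}. B) Abhyankar valuations were uniformized in every dimension by Knaf and Kuhlmann \cite{KK1}; see also Teissier \cite{Tei} and Cutkosky \cite{Cu}. C) Knaf and Kuhlmann \cite{KK2} extended this to the case where $K$ lies in the completion of a subfield on which $\nu$ is an Abhyankar valuation. D) Every valuation can be uniformized after a finite extension of $K$, which can be taken to be separable \cite{KK2} or purely inseparable \cite{Tem}. E) Cutkosky and Mourtada \cite{CM} showed that the obstruction to Zariski's method is the defect of finite extensions of valued fields. This defect does occur for the valuations that we consider.

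Let us describe these valuations. Suppose that $\nu$ has rank one, residue field $k$ and value group $\Gamma\simeq\ZZ^r$. Choose $x_1,\dots,x_r\in K$ whose values form a basis of $\Gamma$, and put
\[
F_0=k(x_1,\dots,x_r),\qquad c(\nu)=\operatorname{trdeg}\big(K\wh F_0/\wh F_0\big)\leq n-r,
\]
where the compositum is taken in the completion $\wh K$. The extension $K/F_0$ is immediate. Examples are the function fields $K\supset F_0$ inside the field of Hahn series $k(\!(\tau^\Gamma)\!)$. For $r\geq2$ the group $\Gamma$ is dense in $\RR$, and a series whose support is infinite and bounded does not lie in $\wh F_0$. In this setting, case C) for the subfield $F_0$ is the case $c(\nu)=0$.

\subsection{}
We prove the following.

\begin{Theorem}\label{main}
Let $k$ be a perfect field of characteristic $p>0$ and let $K/k$ be finitely generated of transcendence degree $n$. Let $\nu$ be a rank one valuation of $K/k$ with residue field $k$ and value group isomorphic to $\ZZ^r$. Assume that $r\geq n-2$ or, more generally, that $c(\nu)\leq2$. Then for every finite set $Z\subset\calO_\nu\setminus\{0\}$ there is a local ring $B$, essentially of finite type over $k$, with fraction field $K$ and dominated by $\calO_\nu$, such that:
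\begin{itemize}
\item[a)] $B$ is regular, with a regular system of parameters $x'_1,\dots,x'_r,t_1,\dots,t_{n-r}$ in which the $x_i'$ form a basis of the group of Laurent monomials in $x_1,\dots,x_r$;
\item[b)] every element of $Z$ is a unit of $B$ times a monomial in $x'_1,\dots,x'_r$.
\end{itemize}
In particular, $\nu$ admits local uniformization.
\end{Theorem}

\begin{Corollary}\label{fourfolds}
Let $K$ be a function field of transcendence degree $4$ over an algebraically closed field $k$ of characteristic $p$. Every valuation of $K/k$ with finitely generated value group admits local uniformization.
\end{Corollary}

These results do not settle the general problem. We do not treat value groups which are not finitely generated, nor the case $c(\nu)\geq3$. Remark \ref{limit} identifies the step of the proof that needs $c(\nu)\le 2$.

The proof starts from a familiar fact about the Berkovich line: a point of type $4$ becomes the Gauss point of a disc over a spherically complete ground field. Let $K/F$ be immediate and let $\Omega\supset K$ be a spherically complete immediate extension. The reduction of $\Omega\otimes_F\Omega$ is the Hopf algebra of a unipotent group scheme $\calG$, and the reduction of $K\otimes_F\Omega$ is a union of coordinate rings of homogeneous spaces of $\calG$. The residue fields that we have to use are imperfect, so these spaces could be non-trivial forms of affine space. The concern is real. Kuhlmann \cite{Ku1} used additive polynomials to construct a henselian defectless field which is not existentially closed in an immediate function field. For the ground fields that we need, we show in \S\ref{Group} that all algebraic quotients of $\calG$ are split. This produces polynomial coordinates.

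If these coordinates exhaust the reduction, we continue by induction over a larger ground field. Otherwise we are left with a point of a curve whose residue field is an infinite algebraic extension, and in \S\ref{Curves} we show that such a point has regular models. Both constructions take place over an ultrapower of $F$. They descend to $F$ because they are expressed by systems of Hensel equations with strict inequalities, which we study in \S\ref{Charts}. The theorem is proved in \S\ref{Proof}, and \S\ref{Appl} contains its applications.

\section{Valued fields and normed spaces}\label{Prel}

\subsection{Standard fields}
A \emph{valued field} will be a field $F$ of characteristic $p$ with a non-trivial non-archimedean absolute value. We write $\calO_F$, $\mm_F$, $\wt F$ for its valuation ring, maximal ideal and residue field. An extension is \emph{immediate} if it changes neither $|F^\times|$ nor $\wt F$. The field $F$ is \emph{defectless} if $\sum e_if_i=[F':F]$ for every finite extension $F'/F$. We use two classical results.
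\begin{itemize}
\item Every valued field has a spherically complete immediate extension, and spherically complete fields are defectless \cite{Ka}, \cite[\S3.6]{BGR}.
\item (Stability theorem.) If $L$ is defectless, then $L(Y_1,\dots,Y_s)$ with the Gauss absolute value is defectless, and so is its completion \cite[\S\S3.6.2, 5.3.2]{BGR}, \cite{Ku2}.
\end{itemize}

\begin{Definition}
A valued field $F$ is \emph{standard} if it is the completion of $L_0(Y)=L_0(Y_1,\dots,Y_s)$ for the Gauss absolute value, where $s\geq1$ and $L_0$ is spherically complete with $|L_0^\times|=\RR_{>0}$ and $[L_0:L_0^p]<\infty$.
\end{Definition}

Let $F$ be standard. Choose an orthonormal basis of $L_0$ over the spherically complete field $L_0^p$. Let $(b_\alpha)$ be the finite family of products of its elements with the monomials $Y^\gamma$, $0\leq\gamma_i<p$. This is an orthonormal basis of $L_0(Y)$ over $L_0(Y)^p$ and of $F$ over $F^p$. Its residues form a basis of $\wt F$ over $\wt F^p$.

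\begin{Lemma}\label{standard}
Every immediate extension of $F$ or of $L_0(Y)$ is separable, and $F$ is algebraically closed in its immediate extensions. If $\Omega$ is a spherically complete immediate extension of $F$, then $(b_\alpha)$ is an orthonormal basis of $\Omega$ over $\Omega^p$.
\end{Lemma}

\begin{proof}
In an immediate extension $K$ the $b_\alpha$ stay orthonormal over $K^p$, as one sees on residues. MacLane's criterion gives separability. The second assertion holds because $F$ is complete and defectless. Finally, $\Omega$ is immediate over the spherically complete field $\bigoplus b_\alpha\Omega^p$, hence equal to it.
\end{proof}

\subsection{Ultrapowers}\label{ultra}
Fix a non-principal ultrafilter on $\mathbb N$, and take all limits over $m\in\mathbb N$ along it. The \emph{ultraproduct} of valued fields $F_m$ is the ring of bounded sequences $(a^{(m)})$ modulo those with $\lim|a^{(m)}|=0$. It is a field with absolute value $\lim|a^{(m)}|$; see \cite{Di}. If all $F_m$ are equal to $F$, we denote it by $F^*$. It contains $\wh F$.

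An ultraproduct is spherically complete. Indeed, take decreasing closed balls with centres $a_j$ and radii $r_j$. Choose decreasing sets $I_j$ in the ultrafilter, with empty intersection, such that $|a_i^{(m)}-a_j^{(m)}|\leq r_i+1/j$ for $i\leq j$ and $m\in I_j$. The sequence equal to $a_j^{(m)}$ on $I_j\setminus I_{j+1}$ defines a point of all the balls.

Suppose that every $|F_m^\times|$ is dense in $\RR_{>0}$. Then the ultraproduct $L$ has value group $\RR_{>0}$. If moreover every $F_m$ has an orthogonal basis over $F_m^p$ with $q$ elements, then $[L:L^p]\leq q$, as one sees by scaling these bases to have absolute values in $[1/2,1]$.

\subsection{Reduction of normed spaces}\label{normed}
The \emph{reduction} of a normed space is its closed unit ball modulo its open unit ball. The class of $v$ is denoted by $\bar v$. Let $F$ be complete. For every $\epsilon>0$, a finite dimensional normed $F$-space has a basis with
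\begin{equation}\label{almost}
\max_i|a_i|\,\|v_i\|\leq(1+\epsilon)\Big\|\sum a_iv_i\Big\|\qquad(a_i\in F),
\end{equation}
and the basis can be adapted to a given subspace. The inequality persists, for the tensor product norm, under extension of scalars. So extension of scalars preserves subspace norms and quotient norms. Over a spherically complete field one can take $\epsilon=0$. For all of this see \cite[Chapter 2]{BGR} or \cite{vR}.

Let $L\supset F$ be spherically complete with $|L^\times|=\RR_{>0}$. For a normed $F$-space $V$, let $\omega_L(V)$ be the reduction of $V\otimes_FL$. If $V$ is finite dimensional, then $V\otimes_FL$ has an orthonormal basis, so $\dim_{\wt L}\omega_L(V)=\dim_FV$. In general $\omega_L(V)$ is the union of the $\omega_L(P)$ for $P\subset V$ finite dimensional, and for such $P$ we have
\begin{equation}\label{exact}
\omega_L(V/P)=\omega_L(V)/\omega_L(P),\qquad \omega_{L'}(V)=\omega_L(V)\otimes_{\wt L}\wt L'
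\end{equation}
for every spherically complete $L'\supset L$.

If $K/F$ is an extension of valued fields, then
\begin{equation}\label{isometric}
K\otimes_FF^*\longrightarrow K^*\quad\text{is isometric.}
\end{equation}
Indeed, \eqref{almost} holds with $a_i\in F^*$ both for the tensor product norm and in $K^*$, and $\epsilon$ is arbitrary.

\section{Charts}\label{Charts}

In this section $F$ is an arbitrary valued field. A \emph{pointed algebra} is a finitely generated $F$-algebra $R$ with a multiplicative seminorm extending the absolute value of $F$. Its \emph{field} is the valued field $\operatorname{Frac}(R/\pp)$, where $\pp$ is the kernel of the seminorm. A subset $S\subset R$ is \emph{small} if it is finite and $|s|<1$ for all $s\in S$. Every small set is contained in a small set which generates $R$.

\begin{Definition}\label{system}
A \emph{system of type $(e,d)$} for a small set $S$ consists of an element $f\in R$ with $|f|\neq0$, tuples $y\in R_f^e$, $t\in R_f^d$, $w\in R_f^l$ for some $l$, and polynomials $h\in F[Y]$ and $G_1,\dots,G_l\in F[Y,T,W]$, such that:
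\begin{enumerate}
\item all entries of $t$ and $w$ have seminorm $<1$, and the entries of $w$ include the elements of $S$ and an element $\lambda/f$ with $\lambda\in F^\times$;
\item $h(y)\,w_i=G_i(y,t,w)$ for all $i$;
\item $|g(y)|<|h(y)|$ for every coefficient $g\in F[Y]$ of $G_i$, viewed as a polynomial in $T,W$.
\end{enumerate}
A \emph{$d$-chart} is a system of type $(0,d)$. Its equations can be written $w=G(t,w)$, where $G$ has coefficients in $\mm_F$. We say that $R$ \emph{has $d$-charts} if every small set has one.
\end{Definition}

One can always append to $w$ a sufficiently small scalar multiple of a polynomial in $t$ and $w$. We use this without comment to restore the last requirement of (1) when $f$ is changed.

\begin{Lemma}\label{elementary}
a) If $|g|\neq0$ and $R_g$ has $d$-charts, then so does $R$.

b) If $v_1,\dots,v_j$ have seminorm $0$ and $R/(v_1,\dots,v_j)$ has $d$-charts, then $R$ has $(d+j)$-charts.

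c) Assume that $|F^\times|$ is dense. Suppose that $S$ has a system of type $(e,d)$ and that $F[Y]_h$, pointed by $Y\mapsto y$, has $e$-charts. Then $S$ has an $(e+d)$-chart.
\end{Lemma}

\begin{proof}
For a), add a small multiple of $1/g$ to $S$.

For b), we may assume that $S$ generates $R$. Lift a chart for the image of $S$, in such a way that $S$ and $\lambda/f$ occur in $w$. Then $R_f=F[w]$, so $w_i=G_i(t,w)+\sum_av_aP_{ia}(w)$ for some polynomials $P_{ia}$. Choose $\pi\in F^\times$ such that all $\pi P_{ia}$ have coefficients in $\mm_F$, and append the elements $v_a/\pi$ to $t$.

For c), choose $\pi\in\mm_F$ with $|g(y)|<|\pi h(y)|$ for all the coefficients $g$ in (3). Take an $e$-chart $(t',w')$ in $F[Y]_h$ for the elements $g/(\pi h)$ and a small multiple of $1/h$, and substitute $Y=y$. After division by $h(y)$, the equations (2) express each $w_i$ as $\pi$ times a sum of monomials in $t,w,w'$. So $(t,t')$ and $(w,w')$ form a chart.
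\end{proof}

Let $F\subset F'\subset F^*$. We point $R\otimes_FF'$ by
\[
\Big|\sum a_j\otimes\lambda_j\Big|=\lim\Big|\sum a_j\lambda_j^{(m)}\Big|.
\]
If $K$ is the field of $R$, this is the seminorm induced from $K^*$.

\begin{Proposition}\label{descent}
Let $S$ be a small set which generates $R$. If $S$ has a system of type $(e,d)$ in $R\otimes_FF'$, then it has one in $R$.
\end{Proposition}

\begin{proof}
The system involves finitely many scalars from $F^*$. Representing them by sequences, we get data $f^{(m)},y^{(m)},t^{(m)},w^{(m)},h^{(m)},G_i^{(m)}$ over $F$. We arrange that $w^{(m)}$ contains $S$ and $\lambda^{(m)}/f^{(m)}$. For $N$ large, equation (2) multiplied by $f^N$ is an identity in $R\otimes_FF^*$. Hence
\[
h^{(m)}(y^{(m)})\,w_i^{(m)}-G_i^{(m)}(y^{(m)},t^{(m)},w^{(m)})=q_i^{(m)}\big/(f^{(m)})^N,
\]
where the $q_i^{(m)}$ lie in a fixed finite dimensional subspace of $R$ and their coordinates tend to $0$. Since $S$ generates $R$ and $\lim|\lambda^{(m)}|>0$, the right side is a polynomial in $w^{(m)}$ of bounded degree whose coefficients tend to $0$. Add this polynomial to $G_i^{(m)}$. Now (2) holds exactly. The finitely many inequalities in (1) and (3) are strict in the limit, so they hold for some $m$.
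\end{proof}

\section{The group scheme of an immediate extension}\label{Group}

Throughout this section $F$ is standard, $\kappa=\wt F$, and $K/F$ is immediate. The field $\kappa$ is infinite. Our aim is the following result.

\begin{Theorem}\label{coordinates}
Put $L=F^*$, and let $V\subset K$ be a finite dimensional $F$-subspace. There are $z_1,\dots,z_e\in K$ and elements $\eta_1,\dots,\eta_e\in K\otimes_FL$ of norm one such that
\begin{itemize}
\item[a)] $L[\eta_1,\dots,\eta_e]=L[z_1,\dots,z_e]$;
\item[b)] $\bar\eta_1,\dots,\bar\eta_e$ are algebraically independent over $\wt L$;
\item[c)] $\omega_L(V)\subset\wt L[\bar\eta_1,\dots,\bar\eta_e]$.
\end{itemize}
\end{Theorem}

\subsection{The Hopf algebra}
Fix a spherically complete immediate extension $\Omega$ of $K$. Write $\omega=\omega_\Omega$, and let $H=\omega(\Omega)$ be the reduction of $\Omega\otimes_F\Omega$. The two factors give the same $\kappa$-algebra structure on $H$, because $\wt\Omega=\wt F$.

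For a normed $F$-space $V$, the reduction of
\[
V\otimes_F\Omega\otimes_F\Omega=(V\otimes_F\Omega)\otimes_\Omega(\Omega\otimes_F\Omega)
\]
is $\omega(V)\otimes_\kappa H$, as one sees with orthonormal bases. The map $v\otimes a\mapsto v\otimes a\otimes1$ induces $\xi\mapsto\xi\otimes1$. The map $v\otimes a\mapsto v\otimes1\otimes a$ induces a map
\[
\rho:\omega(V)\longrightarrow\omega(V)\otimes_\kappa H .
\]
For $V=\Omega$ this is a comultiplication on $H$. With the counit induced by $a\otimes b\mapsto ab$ and the antipode induced by $a\otimes b\mapsto b\otimes a$, it makes $H$ a commutative Hopf algebra. The axioms are the reductions of the corresponding identities for $\Omega\otimes_F\Omega$. In the same way $\rho$ makes $\omega(V)$ a representation of $\calG=\Spec H$, functorially for maps of norm at most one.

\begin{Lemma}\label{invariants}
The space $\omega(V)^{\calG}$ is the reduction of $V$.
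\end{Lemma}

\begin{proof}
The reduction of $V$ clearly consists of invariants. Conversely, let $v=\sum v_j\otimes a_j$ have norm at most one and invariant class. This means that
\[
\Big\|\sum v_j\otimes1\otimes a_j-\sum v_j\otimes a_j\otimes1\Big\|<1 .
\]
By \eqref{almost}, there is an $F$-linear form $\tau$ of norm at most $1+\epsilon$ on the span of $1$ and the $a_j$, with $\tau(1)=1$. Apply $\tau$ to the last factor. For small $\epsilon$ we get $\|\sum\tau(a_j)v_j\otimes1-v\|<1$.
\end{proof}

By an \emph{algebraic quotient} of $\calG$ we mean the spectrum of a finitely generated Hopf subalgebra of $H$. Every finite subset of $H$ lies in such a subalgebra.

Let $M$ be the reduction of $\Omega/F$. Thus $M$ consists of the $a\in\Omega$ at distance at most $1$ from $F$, modulo those at distance less than $1$. It is a $\kappa$-vector space with a $p$-th power map. Let $h\in H$ be primitive, that is, a homomorphism $\calG\to\GG_a$. Its class in $H/\kappa=\omega(\Omega/F)$ is invariant, so it lies in $M$ by Lemma \ref{invariants}. Concretely, $h$ is the reduction of some $a\otimes1-1\otimes a'$, and its class is that of $a$. This gives an injection of the space of primitive elements into $M$, which is $\kappa$-linear and commutes with $p$-th powers.

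\begin{Proposition}\label{smooth}
Every algebraic quotient $U$ of $\calG$ is unipotent, smooth and connected.
\end{Proposition}

\begin{proof}
A normed line has a vector of norm one, since $|F^\times|=\RR_{>0}$. So $\omega$ sends it to the trivial representation. By \eqref{exact}, $\omega(V)$ is a successive extension of trivial representations whenever $V$ is finite dimensional. The regular representation $H$ is a union of such representations, so $U$ is unipotent.

By Lemma \ref{standard}, $\Omega=F\otimes_{F^p}\Omega^p$ isometrically. Hence $\Omega\otimes_F\Omega$ is the orthogonal sum of the spaces $b_\alpha(\Omega^p\otimes_{F^p}\Omega^p)$, and
\[
\Big\|\sum b_\alpha u_\alpha^p\Big\|=\max_\alpha\|u_\alpha\|^p\qquad(u_\alpha\in\Omega\otimes_F\Omega).
\]
Therefore $H\otimes_\kappa\kappa^{1/p}$ is reduced. So $H$ is geometrically reduced and $U$ is smooth.

Suppose that $U$ is not connected. The non-trivial unipotent group $\pi_0(U)$ has a non-zero homomorphism to $\GG_a$, whose image is finite \'etale. So there is a non-zero class $\bar a\in M$ which is killed by a separable additive polynomial. Lift this polynomial to an additive polynomial $Q$ over $\calO_F$. Then $Q(a)=c+\epsilon$ with $c\in F$ and $|\epsilon|<1$. By Hensel's lemma, $\epsilon=Q(u)$ with $u\in\mm_\Omega$. Now $a-u$ is algebraic over $F$, so it lies in $F$ by Lemma \ref{standard}. This gives $\bar a=0$, a contradiction.
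\end{proof}

\subsection{Cartier operators and splitness}
Define additive operators $C_\alpha$ on $\Omega$ by
\[
a=\sum_\alpha b_\alpha\,(C_\alpha a)^p .
\]
They preserve $F$ and $L_0(Y)$, and they satisfy $C_\alpha(u^pa)=u\,C_\alpha a$ and $|a|=\max|C_\alpha a|^p$. The last equality also holds with the distance to $F$ in place of the absolute value. So the $C_\alpha$ act on $M$, and every $m\in M$ is uniquely of the form $\sum \bar b_\alpha m_\alpha^p$, with $m_\alpha=C_\alpha m$.

The next lemma is the place where we use more about $F$ than its being defectless. Its proof uses the degree estimate familiar from Christol's theorem \cite{Ch}. It is related to the optimal approximation property of van den Dries and Kuhlmann \cite{DK}.

\begin{Lemma}\label{cartier}
Let $J\subset M$ be a finite dimensional subspace which is contained in the $\kappa$-span of the sets $C_\alpha J$. Then $J=0$.
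\end{Lemma}

\begin{proof}
Let $a\in\Omega^q$ be a column vector which lifts a basis of $J$. For $\lambda\in\kappa$ and $m\in M$, the element $C_\alpha(\lambda m)$ is a $\kappa$-linear combination of the $C_\beta m$. So the hypothesis gives
\[
a=\Psi(a)+c+\epsilon,\qquad\Psi=\sum_\alpha A_\alpha C_\alpha ,
\]
where the $A_\alpha$ are matrices over $\calO_F$, $c\in F^q$ and $|\epsilon|<1$. By density we may take the entries of $A_\alpha$ and $c$ in $L_0(Y)$. The operator $\Psi$ is additive and $|\Psi v|\leq|v|^{1/p}$. Iterating the equation, we obtain
\begin{equation}\label{iterate}
\Big|a-\sum_{j<N}\Psi^jc\Big|\leq\max\big(1,|a|^{1/p^N}\big)\qquad\text{for all }N.
\end{equation}

Let $h\in L_0[Y]$ be a common denominator of $c$ and the $A_\alpha$. Put
\[
V_D=\{g/h^2:\ g\in L_0[Y]^q,\ \deg g\leq D\}.
\]
We have $C_\alpha(g/h^2)=C_\alpha(gh^{p-2})/h$, and $C_\alpha$ sends a polynomial of degree $D'$ to one of degree at most $D'/p$. So for large $D$ the space $V_D$ contains $c$ and is stable under $\Psi$. By \eqref{iterate}, the distance from $a$ to $V_D$ is at most $1$. This distance is attained, because $V_D$ is finite dimensional over the spherically complete field $L_0$. Hence each entry of $a$ lies in $F+\calO_\Omega=F+\mm_\Omega$, and its class in $M$ is zero.
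\end{proof}

A smooth connected unipotent group is \emph{split} if it is a successive extension of copies of $\GG_a$, and \emph{wound} if it contains no copy of $\GG_a$. We need the following results of Tits \cite[Appendix B]{CGP}.
\begin{itemize}
\item[(T1)] A smooth connected unipotent group which is not split has a non-trivial wound quotient which is commutative and killed by $p$. (Apply Theorem B.3.4, and then Proposition B.3.2 repeatedly.)
\item[(T2)] Over an infinite field, a smooth commutative affine group of dimension $u$ which is killed by $p$ is the kernel of a non-zero additive polynomial on $\GG_a^{u+1}$ (Proposition B.1.13).
\item[(T3)] A non-trivial split unipotent group has a central subgroup $\GG_a$ (Proposition B.3.2).
\end{itemize}
Recall also that quotients of split groups are split.

\begin{Proposition}\label{split}
Every algebraic quotient of $\calG$ is split.
\end{Proposition}

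\begin{proof}
By (T1), it is enough to show that an algebraic quotient $U$ which is commutative and killed by $p$ is a vector group. Let $u=\dim U$. For a finite dimensional space $N$ of primitive elements of $\kappa[U]$, let $N^{(p)}$ be the span of their $p$-th powers. We view these spaces inside $M$. The uniqueness of the expression $\sum\bar b_\alpha m_\alpha^p$ shows that $\dim N^{(p)}=\dim N$ and $C_\alpha N^{(p)}\subset N$. Call $N$ \emph{good} if it generates the algebra $\kappa[U]$ and
\[
\dim(N+N^{(p)})-\dim N=\dim N-\dim(N\cap N^{(p)})\leq u .
\]

Good spaces exist. Indeed, write $U$ as in (T2), with coordinates $m_0,\dots,m_u$ and an equation of degree $p^s$. We may assume $s\geq1$, since otherwise $U$ is a vector group. Let $N$ be the span of the $m_i^{p^j}$ with $j<s$. The equation is a non-trivial linear relation between the $u+1$ elements $m_i^{p^s}$ modulo $N$, so $N$ is good.

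Now let $N$ be good of minimal dimension. Put $J=N\cap N^{(p)}$, and let $N'\subset N$ be the span of the sets $C_\alpha J$. Suppose that $J\not\subset N'$. Choose a hyperplane $N_1$ of $N$ which contains $N'$ but not $J$. Then $J\subset N_1^{(p)}$ and $N=N_1+J$, so $N_1$ generates $\kappa[U]$. Moreover $N_1\cap N_1^{(p)}$ contains $N_1\cap J$, which has dimension $\dim J-1$. So $N_1$ is good, against minimality.

Hence $J\subset N'$, and $J=0$ by Lemma \ref{cartier}. Thus $\dim N\leq u$. A basis of $N$ embeds $U$ as a closed subgroup of $\GG_a^{\dim N}$, and by dimension this embedding is an isomorphism.
\end{proof}

\subsection{Polynomial coordinates}
The next lemma is a form of Rosenlicht's theorem on homogeneous spaces of split groups \cite{Ro}.

\begin{Lemma}\label{triangular}
Let $\calA\subset H$ be a finitely generated $\calG$-stable subalgebra. Then $\calA=\kappa[\theta_1,\dots,\theta_e]$, where the $\theta_i$ are algebraically independent and
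\[
\rho(\theta_i)-\theta_i\otimes1\in\kappa[\theta_1,\dots,\theta_{i-1}]\otimes H .
\]
\end{Lemma}

\begin{proof}
Choose an algebraic quotient $U$ with $\calA\subset\kappa[U]$. Then $U$ acts on the right on the geometrically reduced scheme $X=\Spec\calA$, and $U\to X$ is a dominant orbit map. Orbits of unipotent groups in affine schemes are closed. So $X=U_0\backslash U$ for a closed subgroup scheme $U_0$.

We show by induction on $\dim U$ that every such quotient of a split group is affine and has coordinates as stated. Let $Z\simeq\GG_a$ be central in $U$, as in (T3). The induction hypothesis applies to $X'=U_0Z\backslash U$, which is a quotient of $U/Z$. The map $X\to X'$ is a torsor under $Z/(Z\cap U_0)$, and this group is trivial or isomorphic to $\GG_a$. In the first case we are done. In the second case the torsor is trivial because $X'$ is affine. So $\kappa[X]=\kappa[X'][\theta]$, where $Z$ acts on $\theta$ by translations. As $Z$ is central, the function $\theta(xg)-\theta(x)$ on $X\times U$ is invariant under the action of $Z$ on $x$. It is therefore a function on $X'\times U$.
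\end{proof}

\begin{proof}[Proof of Theorem \ref{coordinates}]
Apply Lemma \ref{triangular} to the subalgebra of $\omega(K)\subset H$ generated by $\omega(V)$. We construct $z_i\in K$ inductively so that
\[
\omega(F[z_1,\dots,z_i])=\kappa[\theta_1,\dots,\theta_i].
\]
Given $z_1,\dots,z_{i-1}$, choose a finite dimensional subspace $P_i\subset F[z_1,\dots,z_{i-1}]$ with $\rho(\theta_i)-\theta_i\otimes1\in\omega(P_i)\otimes H$. The image of $\theta_i$ in $\omega(K)/\omega(P_i)=\omega(K/P_i)$ is non-zero and invariant. By Lemma \ref{invariants} it is the reduction of the class of some $z_i\in K$. Hence
\begin{equation}\label{step}
\omega(P_i+Fz_i)=\omega(P_i)\oplus\kappa\theta_i .
\end{equation}
Lift $\theta_i$ to $(P_i+Fz_i)\otimes_F\Omega$. This lift and the previous ones generate the $\Omega$-algebra $F[z_1,\dots,z_i]\otimes_F\Omega$. Their monomials are orthonormal, since they have linearly independent reductions. This completes the induction.

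We now pass from $\Omega$ to $L$. Choose $\eta_i\in(P_i+Fz_i)\otimes_FL$ of norm one with $\bar\eta_i\notin\omega_L(P_i)$. The coefficient of $z_i$ in $\eta_i$ is non-zero, which gives a). Embed $L$ and $\Omega$ over $F$ in a spherically complete field $L'$. By \eqref{exact} and \eqref{step}, in $\omega_{L'}(K)$ the element $\bar\eta_i$ is a non-zero multiple of $\theta_i$ plus a polynomial in $\theta_1,\dots,\theta_{i-1}$. So b) and c) hold after extension of scalars to $\wt L'$, and therefore over $\wt L$.
\end{proof}

\section{Points of curves with infinite residue extension}\label{Curves}

In this section $L$ is spherically complete with $|L^\times|=\RR_{>0}$, and $F_1=L(\eta)$ is a rational function field in one variable with the Gauss absolute value. We write $\calO_1,\mm_1,\kappa_1$ for its valuation ring, maximal ideal and residue field. The proof of the next result is a variant of the genus inequality for valued function fields \cite{GMP}.

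\begin{Proposition}\label{curve}
Let $R_1$ be a regular domain of dimension one, finitely generated over $F_1$. Let its fraction field $E$ carry an extension of the absolute value such that $\wt E/\kappa_1$ is algebraic of infinite degree. Let $S\subset R_1\cap\calO_E$ be finite. Then there is a local ring $B\supset S$, dominated by $\calO_E$, flat and essentially of finite presentation over $\calO_1$, such that $B\otimes_{\calO_1}F_1$ is a localization of $R_1$ and $B/\mm_1B$ is a discrete valuation ring.
\end{Proposition}

\begin{proof}
Let $C$ be the regular projective curve containing $\Spec R_1$, and let $D$ be the reduced complement. Put
\[
N=\deg D-\chi(C,\calO_C).
\]
The image of $R_1\cap\calO_E$ in $\wt E$ has fraction field $\wt E$, because $|F_1^\times|=\RR_{>0}$. It is algebraic over $\kappa_1$, so it equals $\wt E$. We can therefore enlarge $S$ so that it generates $R_1$ and its residues generate an extension of $\kappa_1$ of degree greater than $N$.

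The special fibre of the flat $\calO_1$-algebra $\calO_1[S]$ has dimension at most one, and $\kappa_1$ is infinite. By Noether normalization there is an $\calO_1$-linear combination $\phi$ of the elements of $S$ such that $R_1$ is finite over $F_1[\phi]$ and $\calO_1[S]\otimes\kappa_1$ is finite over $\kappa_1[\phi]$. Let $\calC$ be the normalization in $E$ of the projective line over $\calO_1$ with coordinate $\phi$. Let $\calR$ be the integral closure of $\calO_1[\phi]$ in $E$.

We claim that $\calC\to\mathbb P^1_{\calO_1}$ is finite locally free and that the special fibre $\calC_s$ is reduced. Let $\|\cdot\|$ be the maximum of the extensions to $E$ of the Gauss absolute value of $F_1(\phi)$. Looking at minimal polynomials, we see that $\calR=\{a\in R_1:\|a\|\leq1\}$. By the stability theorem and weak approximation, $E$ has an orthonormal basis $(e_i)$ over $F_1(\phi)$. After dividing it by a polynomial of Gauss norm one, we have $R_1\subset\bigoplus F_1[\phi]e_i$, and so
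\[
\calR=R_1\cap\bigoplus\calO_1[\phi]e_i .
\]
A finitely generated $\calO_1[\phi]$-module without $\calO_1$-torsion is finitely presented \cite[Tag 053E]{St}. We apply this first to $(\bigoplus\calO_1[\phi]e_i)/\calR$ and then to $\calR$, and find that $\calR$ is finitely presented. The ring $\calR/\mm_1\calR$ embeds in the product of the residue fields of the extensions of the Gauss absolute value. So it is reduced, and it is torsion free over $\kappa_1[\phi]$. The same argument applies with $\phi^{-1}$ in place of $\phi$. The claim follows from the fibrewise criterion for flatness. In particular $\chi(\calC_s,\calO)=\chi(C,\calO)$.

Let $Z$ be the curve obtained from $\calC_s$ by normalizing it away from $\phi=\infty$. The ring $H^0(Z,\calO_Z)$ is a product of fields, one for each connected component, and each component contains a point over $\phi=\infty$. By flatness, all the points of $\calC_s$ over $\phi=\infty$ lie on the closure of $D$, which is finite flat of degree $\deg D$ over $\calO_1$. Hence $h^0(Z,\calO_Z)\leq\deg D$, and
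\begin{equation}\label{delta}
\dim_{\kappa_1}(\calO_Z/\calO_{\calC_s})=\chi(Z,\calO)-\chi(\calC_s,\calO)\leq N .
\end{equation}

Let $B$ be the localization of $\calR$ at $\calR\cap\mm_E$. It is the local ring of $\calC$ at a closed point $P$ of $\calC_s$. The algebra $\calO_1[S]$ is quasi-finite over $\calO_1[\phi]$ along its special fibre, so Zariski's Main Theorem gives $S\subset B$. Thus $[\kappa(P):\kappa_1]>N$. If $\calC_s$ were not normal at $P$, the left side of \eqref{delta} would be at least $[\kappa(P):\kappa_1]$. So $B/\mm_1B$ is a discrete valuation ring.
\end{proof}

\section{Existence of charts and local uniformization}\label{Proof}

\subsection{Charts over a standard field}

\begin{Theorem}\label{charts}
Let $F$ be standard. Let $R$ be a pointed $F$-algebra, smooth of pure dimension $d$, whose field $K$ is immediate over $F$ and has transcendence degree $c\leq2$. Then $R$ has $d$-charts.
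\end{Theorem}

\begin{proof}
We use induction on $c$, for all $F$ and $R$ at once. By Lemma \ref{elementary} a) we may localize $R$. The extension $K/F$ is separable by Lemma \ref{standard}. So we may assume that the kernel $\pp$ of the seminorm is generated by $d-c$ elements and that $R/\pp$ is smooth. By Lemma \ref{elementary} b) we may then assume that $R\subset K$ and $d=c$. If $c=0$, then $R=F$ by Lemma \ref{standard}, and constant polynomials $G_i$ give a chart.

Let $c\geq1$. Put $L=F^*$ and $\ell=\wt L$, and let $E=KL\subset K^*$. By \eqref{isometric}, $E$ is the fraction field of $K\otimes_FL$, and $\wt E$ is the fraction field of $\omega_L(K)$. By Theorem \ref{coordinates}, every finite subset of $\wt E$ lies in a purely transcendental subfield $\ell(\bar\eta_1,\dots,\bar\eta_e)$. The absolute value on $L(\eta)=L(z)$ is then the Gauss absolute value in $\eta$. We have $\wt E\neq\ell$, since $\dim\omega_L(V)=\dim V$ for all finite dimensional $V\subset K$.

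\smallskip
\emph{Case 1: $\wt E$ is finitely generated over $\ell$.} Choose $z$ and $\eta$ with $\wt E=\ell(\bar\eta)$. Then $e\geq1$ and $E/L(z)$ is immediate.

We first show that $F[z]_h$ has $e$-charts for every non-zero $h\in F[z]$. Since $K/F$ is immediate, every non-zero element of $F[z]$ is a constant times $1+b$, with $b\in F[z]$ and $|b|<1$. So every element $s$ of a small generating set of $F[z]_h$ satisfies an equation
\[
s=a(1+b_1)-b_2s,\qquad a\in\mm_F,\quad b_1,b_2\in F[z],\quad|b_1|,|b_2|<1 .
\]
As polynomials in $\eta$, the $b_i$ have coefficients in $\mm_L$. If $\pi\in\mm_L$ and $|\pi|$ is close enough to $1$, the same is true when they are written as polynomials in $t=\pi\eta$. This is an $e$-chart over $L$, and Proposition \ref{descent} gives one over $F$.

Next, $E/L(z)$ is separable by Lemma \ref{standard}. So $dz_1,\dots,dz_e$ are linearly independent in $\Omega^1_{E/L}=\Omega^1_{K/F}\otimes_KE$. After localizing, we may assume that $R$ contains $F[z]$ and is smooth over it of relative dimension $c-e$. Let $F'$ be the closure of $L(z)$ in $F(z)^*$. It is standard by \S\ref{ultra}. The field of the pointed algebra $R\otimes_{F[z]}F'$ lies in $\wh E$, so it is immediate over $F'$. Its transcendence degree is at most $c-e<c$. By induction, this algebra has $(c-e)$-charts.

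Let $S$ be a small generating set of $R$. By Proposition \ref{descent}, applied over the ground field $F(z)$, the set $S$ has a $(c-e)$-chart in $R\otimes_{F[z]}F(z)$. Clearing denominators, we get a system of type $(e,c-e)$ for $S$ in $R$, with $y=z$. Lemma \ref{elementary} c) now gives a $c$-chart.

\smallskip
\emph{Case 2: $\wt E$ is not finitely generated over $\ell$.} Then $e<c$ in every application of Theorem \ref{coordinates}, for otherwise $E/L(\eta)$ and $\wt E/\ell(\bar\eta)$ would be finite. So $c=2$, and we can choose $z$ and $\eta$ with $e=1$. The field $\wt E$ is algebraic of infinite degree over $\ell(\bar\eta)$. We may assume that $z\in R$. Let $S$ be a small generating set of $R$.

Put $R_L=R\otimes_FL$. The ring $R_1=R_L\otimes_{L[\eta]}L(\eta)$ is a localization of the smooth domain $R_L$. So Proposition \ref{curve} applies to $R_1$ and $S$. Let $B$ be the local ring that it provides. It is flat and essentially of finite presentation over $\calO_L$, because $\calO_1$ is the localization of $\calO_L[\eta]$ at $\mm_L\calO_L[\eta]$. The residue field of $B$ is a finitely generated subfield of $\wt E$ of transcendence degree one over $\ell$. It lies in a rational function field in one variable, so by L\"uroth's theorem it equals $\ell(\bar y)$ for some $y\in B$. Let $t\in B$ lift a uniformizer of $B/\mm_LB$.

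Let $A$ be the Gauss valuation ring of $L(Y)$. Consider the local homomorphism
\[
A[T]_{(\mm_A,T)}\longrightarrow B,\qquad Y\mapsto y,\quad T\mapsto t .
\]
Modulo $\mm_L$, it is a map of discrete valuation rings which preserves the uniformizer and the residue field. By the fibrewise criterion for flatness it is essentially \'etale, with trivial residue extension. We apply the local structure theorem for \'etale maps and translate the new variable. We find that $B$ is the localization at $(\mm_A,T,W)$ of
\[
A[T,W]\big/\big(W-Q(T,W)\big),\qquad Q\in\mm_AA[T,W]+(T,W)^2 .
\]
Let $w_0\in B$ be the image of $W$. Every $s\in\mm_B$ satisfies an equation
\begin{equation}\label{fraction}
s=a(t,w_0)-b(t,w_0)\,s,\qquad a,b\in(\mm_A,T,W).
\end{equation}
Since $B\otimes_{\calO_L}L$ is a localization of $R_L$, there is $f\in R_L$, invertible in $B\otimes_{\calO_L}L$, with $y,t,w_0\in(R_L)_f$. We use \eqref{fraction} for the elements of $S$ and for a scalar multiple of $1/f$ which lies in $\mm_B$.

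Choose $\pi\in\mm_L$ with $|\pi|>\max(|t|,|w_0|,|Q(0,0)|)$, and put $t'=t/\pi$ and $w_0'=w_0/\pi$. Written in these variables, the right sides of \eqref{fraction} and of
\[
w_0'=\pi^{-1}Q(\pi t',\pi w_0')
\]
have all their coefficients in $\mm_A$. Clearing denominators in $Y$, we get a system of type $(1,1)$ for $S$ in $R_L$. By Proposition \ref{descent} there is such a system in $R$. The corresponding pointed algebra $F[Y]_h$ has an immediate field of transcendence degree at most one, so it has $1$-charts by induction. Lemma \ref{elementary} c) gives a $2$-chart for $S$.
\end{proof}

\begin{Remark}\label{limit}
Theorem \ref{coordinates} and the reduction step in Case 1 are valid for every $c$. The hypothesis $c\leq2$ is needed in Case 2, to ensure that $E$ has transcendence degree one over $L(\eta)$. We do not know an analogue of Proposition \ref{curve} in higher dimension.
\end{Remark}

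\subsection{Proof of Theorem \ref{main}}
Write $\nu$ as an absolute value. Every element of $K^\times$ has the form $ax^\gamma(1+s)$ with $a\in k^\times$, $\gamma\in\ZZ^r$ and $|s|<1$. The $x_i$ are $p$-independent in $K$, because their values form a basis of $\Gamma/p\Gamma$. So $K/F_0$ is separable. Choose a smooth $F_0$-algebra $R\subset K$ with fraction field $K$, and a small generating set $S$ of $R$ which contains the elements $s$ attached to the members of $Z$. Put $d=n-r$. We claim that $S$ has a $d$-chart.

If $r=1$, then $\wh K=\wh F_0$. The seminorm on the smooth algebra $R\otimes_{F_0}\wh F_0$ is then given by a rational point. The claim follows from Lemma \ref{elementary} a), b) and Proposition \ref{descent}.

Let $r\geq2$, so that every group $p^m\Gamma$ is dense in $\RR$. Let $L_0\subset F_0^*$ be the ultraproduct of the fields $F_0^{p^m}$. It contains the perfect field $k$. By \S\ref{ultra} it is spherically complete, with $|L_0^\times|=\RR_{>0}$ and $[L_0:L_0^p]\leq p^r$. Finitely many distinct exponents $\gamma\in\ZZ^r$ are distinct modulo $p^m$ for large $m$. Hence
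\begin{equation}\label{gauss}
\Big|\sum\lambda_\gamma x^\gamma\Big|=\max|\lambda_\gamma x^\gamma|\qquad(\lambda_\gamma\in L_0).
\end{equation}
Scaling the $x_i$ by elements of $L_0$, we see that the closure $F$ of $L_0(x)$ in $F_0^*$ is standard.

We check that the subfield $KF$ of $K^*$ is immediate over $F$. A finite dimensional $k$-subspace of $K$ has a basis with distinct absolute values. So a non-zero element of the ring generated by $K$ and $L_0$ can be written as $\sum\lambda_\gamma x^\gamma(1+s_\gamma)$, with distinct $\gamma$, with $\lambda_\gamma\in L_0$ and with $s_\gamma\in\mm_K$. By \eqref{gauss}, it differs from $\sum\lambda_\gamma x^\gamma$ by an element of strictly smaller absolute value. So $KL_0/L_0(x)$ is immediate, and so is $KF/F$.

Since $F\supset\wh F_0$, the transcendence degree of $KF/F$ is at most $c(\nu)\leq2$. By Theorem \ref{charts}, the algebra $R\otimes_{F_0}F$ has $d$-charts. Proposition \ref{descent} proves the claim.

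Let $w=G(t,w)$ be the equations of a $d$-chart for $S$. By Zariski's lemma on Perron transforms \cite[Theorem 2]{Za}, finitely many positive elements of $\Gamma$ lie in the monoid generated by some basis of $\Gamma$ with positive entries. So there is a basis $x'_1,\dots,x'_r$ of the group of Laurent monomials, with $|x'_i|<1$, which has the following two properties. The coefficients of $G$ lie in the maximal ideal of $k[x']_{(x')}$. The monomials $x^\gamma$ attached to the members of $Z$ are monomials in $x'$ with non-negative exponents. Put
\begin{equation}\label{ring}
B=k[x',T,W]_{(x',T,W)}\big/\big(W_i-G_i(T,W)\big)_i .
\end{equation}
Since $G_i\equiv0$ modulo $(x')$, the ring $B$ is regular of dimension $r+d=n$, with parameters $x',T$. Thus it is a domain of transcendence degree $n$ over $k$. Sending $T$ to $t$ and $W$ to $w$ defines a local homomorphism $B\to\calO_\nu$. Its image contains $x'$ and $S$, so it has fraction field $K$. Comparing transcendence degrees, we see that the homomorphism is injective. This proves a). Part b) holds because $1+s$ is a unit of $B$ for every $s\in S$. \qed

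\section{Applications}\label{Appl}

\subsection{Fourfolds}

\begin{proof}[Proof of Corollary \ref{fourfolds}]
Let $A\subset\calO_\nu$ be a finitely generated $k$-algebra with fraction field $K$, which we are free to enlarge. Let $R$ be its local ring at the centre of $\nu$. By \cite[Theorem 1.1]{CP}, excellent local domains of dimension at most three have resolutions of singularities. So all valuations which dominate such a ring can be uniformized.

If the residue field of $\nu$ is transcendental over $k$, we may assume that the centre is not a closed point. Then $\dim R\leq3$ and we are done. So let the residue field be $k$. If $\nu$ has rank one, Theorem \ref{main} applies: we have $c(\nu)=0$ for $r=1$, and $c(\nu)\leq2$ for $r\geq2$.

Finally, suppose that $\nu=\nu_1\circ\nu_2$ is composite, with $\nu_1$ and $\nu_2$ non-trivial. We may assume that $A$ contains an element $a$ with $\nu_1(a)=0$ and $\nu(a)>0$. The centre $\pp$ of $\nu_1$ in $R$ is then neither zero nor maximal. So $R_\pp$ and $R/\pp$ have dimension at most three, and this remains true after blowing up along $\nu$. Novacoski and Spivakovsky prove in \cite[\S3.1]{NS} that $\nu$ can be uniformized as soon as $\nu_1$ can be uniformized on $R_\pp$ and, on the resulting model, $\nu_2$ can be uniformized on $R/\pp$. This completes the proof.
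\end{proof}

\subsection{Henselian rationality and rational points}
Kuhlmann \cite{Ku3} proved that an immediate function field in one variable over a tame field is henselian rational. The field $F_0=k(x_1,\dots,x_r)$, with $k$ perfect and with rationally independent real values for the $x_i$, has a value group which is not $p$-divisible. So its henselization $F_0^h$ is not tame. For this field we obtain the following.

\begin{Corollary}
a) Let $K/F_0$ be a finitely generated immediate extension of transcendence degree $d\leq2$. Then $K^h=F_0(t_1,\dots,t_d)^h$ for some $t_1,\dots,t_d\in K$.

b) If a variety of dimension at most two over $F_0$ has a point over an immediate extension of $F_0$, for instance over the field of Hahn series, then it has a point over $F_0^h$.
\end{Corollary}

\begin{proof}
The ring \eqref{ring} is essentially \'etale over $k[x',t]_{(x',t)}$, with trivial residue extension. This gives a).

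For b), let $K$ be the field generated over $F_0$ by affine coordinates of the point. Choose $B$ as in \eqref{ring} so that these coordinates lie in $B\otimes_{k[x']}F_0$. By Hensel's lemma, the system $W=G(0,W)$ has a solution in the maximal ideal of the valuation ring of $F_0^h$. This solution defines an $F_0$-algebra homomorphism $B\otimes_{k[x']}F_0\to F_0^h$, and hence the required point.
\end{proof}

\end{document}
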